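\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\IC}{{\bf C}}
\newcommand{\IR}{{\bf R}}
\newcommand{\IZ}{{\bf Z}}
\newcommand{\IQ}{{\bf Q}}
\newcommand{\IQbar}{\overline{\bf Q}}
\newcommand{\cN}{\mathcal N}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title[Bounded multiplicity for annuli and shells]{Bounded multiplicity for the eigenvalues of annuli and spherical shells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Dirichlet and the Neumann eigenvalues of the Laplacian on any planar annulus have bounded multiplicity. For each boundary condition, all eigenvalues but at most one have multiplicity at most $8$. On a spherical shell of any dimension, all eigenspaces but at most one involve spherical harmonics of at most four degrees. There is no exception if the dimension is odd or if the ratio of the radii is transcendental.
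\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge 2$ be an integer and let $0<a<b$. We consider the Laplacian on
\begin{equation*}
\Omega=\{X\in\IR^d : a<|X|<b\},
\end{equation*}
with either the Dirichlet or the Neumann condition on the whole boundary. The shell and the condition are fixed throughout.

The product of a spherical harmonic of degree $l\ge 0$ and a function $f\neq 0$ of $r=|X|$ is an eigenfunction with eigenvalue $\lambda$ precisely when $f$ satisfies the boundary condition and
\begin{equation}
\label{eq:radial}
-(r^{d-1}f')'+l(l+d-2)r^{d-3}f=\lambda r^{d-1}f .
\end{equation}
This problem has simple eigenvalues $\lambda_{l,0}<\lambda_{l,1}<\cdots$. Given an eigenvalue $\lambda>0$ of $\Omega$, we write
\begin{equation*}
x=a\sqrt\lambda,\qquad y=b\sqrt\lambda,\qquad
\cN=\{l\ge 0:\lambda=\lambda_{l,j}\text{ for some }j\}.
\end{equation*}
The multiplicity of $\lambda$ is the sum over $l\in\cN$ of the dimensions of the spaces of spherical harmonics of degree $l$. In the plane it is therefore at most $2\#\cN$. For the planar Dirichlet problem, $\cN$ is the set of $l\ge0$ for which the Bessel functions satisfy
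\begin{equation}
\label{eq:cross}
J_l(x)Y_l(y)=J_l(y)Y_l(x).
\end{equation}
We ask how many degrees can share an eigenvalue.

For the Dirichlet problem on a disk the answer is one. This was Bourget's hypothesis \cite{Bourget}, and it follows from the work of Siegel \cite{Siegel}. Indeed, a common positive zero of $J_l$ and $J_m$ with $l\neq m$ is a zero of a Lommel polynomial, so it is algebraic, whereas the positive zeros of $J_l$ are transcendental. For the Neumann condition and for balls see Helffer and Persson Sundqvist \cite{HPS}.

For annuli the hypothesis is well known to fail. Take $d=2$ and $b=1$. For a given $a$ we have $\lambda_{m,0}>\lambda_{1,1}$ when $m$ is large, and for this $m$ the inequality is reversed as $a$ tends to $1$. Somewhere in between there is an eigenvalue of multiplicity at least $4$. Each equation (\ref{eq:cross}) defines countably many curves in the $(x,y)$-plane, so such double intersections are to be expected. Triple intersections are unlikely, but we have to control them for all degrees at once.

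The upper bounds known to us for a general annulus grow with $\lambda$. For instance, the two-term Weyl formula of Guo, M\"uller, Wang and Wang \cite{GMWW} implies that a Dirichlet eigenvalue of a planar annulus has multiplicity $O(\lambda^{1/3})$.

Closest in method is the work of Lvovsky and Mangoubi \cite{LM} on the clamped circular plate, later sharpened by Mangoubi and Rosenblatt \cite{MR}. They use a recursion to show that an eigenvalue shared by several degrees is algebraic, and then they apply the Siegel--Shidlovsky Theorem. We adopt this plan, which for a shell meets two new obstacles. There are two unknowns $x$ and $y$, so the algebraic equations that we obtain could hold along a whole curve. And (\ref{eq:cross}) involves $\log(b/a)$, so the Siegel--Shidlovsky Theorem does not apply to it.

We distinguish three cases.

If $x$ or $y$ is transcendental, we show in Theorem \ref{thm:trans} that $\#\cN\le 4$. Four degrees in $\cN$ give an equation $\rho(x)=\rho(y)$, where $\rho$ is a cross-ratio of Lommel polynomials. Five degrees give two such equations. To exclude a common component we expand at a zero of $x$ on it. The degrees are unbounded, but the obstruction reduces to the convexity of one rational function.

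If $x$ and $y$ are algebraic and $d$ is odd, we get a contradiction from the Hermite--Lindemann Theorem. This is Theorem \ref{thm:odd}.

If $x$ and $y$ are algebraic and $d$ is even, we eliminate the logarithm between two eigenvalues. We find in Theorem \ref{thm:even} that this case occurs for at most one $\lambda$.

Together these give our main result, Theorem \ref{thm:main}. Every eigenvalue of $\Omega$, with at most one exception, has $\#\cN\le 4$. In particular, \emph{the multiplicities on every planar annulus are bounded, and all but at most one of them are at most $8$}. An exception can occur only if $d$ is even and $b/a$ is a totally real algebraic number. We expect that it never occurs and that $8$ can be replaced by $4$, but we prove neither.

\section{$x$ or $y$ is transcendental}
\label{sec:trans}

The aim of this section is the following bound.

\begin{theorem}
\label{thm:trans}
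Let $\lambda>0$ be an eigenvalue for which $x$ and $y$ are not both algebraic. Then $\#\cN\le 4$. If in addition $b/a$ is algebraic, then $\#\cN\le 3$.
\end{theorem}

Put $\sigma=d/2-1\ge 0$ and $c_l=2(l+\sigma)$. We work with the vectors
\begin{equation*}
w_l(t)=\bigl(J_{l+\sigma}(t),Y_{l+\sigma}(t)\bigr)
\end{equation*}
and write $[\cdot,\cdot]$ for the determinant. The recurrences and the Wronskian formula in Chapter III of \cite{Watson} read
\begin{equation}
\label{eq:rec}
w_{l-1}+w_{l+1}=\frac{c_l}{t}w_l,\qquad
w_l'=\frac{l+\sigma}{t}w_l-w_{l+1},\qquad
[w_l,w_{l+1}]=-\frac{2}{\pi t}.
\end{equation}
In the Dirichlet case we set $v_l=w_l$. In the Neumann case we set
\begin{equation}
\label{eq:vneumann}
v_l=w_l'-\frac{\sigma}{t}w_l=\frac{l}{t}w_l-w_{l+1}=w_{l-1}-\frac{l+2\sigma}{t}w_l .
\end{equation}
By the last formula in (\ref{eq:rec}), we have $v_l(t)\neq0$ for all complex $t\neq 0$, on any branch.

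The solutions of (\ref{eq:radial}) are the linear combinations of the coordinates of $t^{-\sigma}w_l(t)$ with $t=r\sqrt\lambda$. Hence $l\in\cN$ if and only if
\begin{equation}
\label{eq:parallel}
v_l(y)=\mu_l v_l(x)\quad\text{for some real }\mu_l\neq 0.
\end{equation}

\subsection{Spacing the degrees}

We call a pair of integers $0\le l<m$ \emph{spaced} if $m-l\ge 2$ and if, in the Neumann case, also $(l,m)\neq(0,2)$.

\begin{lemma}
\label{lem:spaced}
For any eigenvalue $\lambda>0$, every pair $l<m$ in $\cN$ is spaced.
\end{lemma}
\begin{proof}
For $n\ge0$ let $\theta_n(t)$ be a continuous argument of $w_n(t)$ on $t>0$. It is strictly increasing, as $[w_n,w_n']=2/(\pi t)$. Since $[w_n,w_{n+1}]<0$, we can choose the branches so that
\begin{equation}
\label{eq:theta}
0<\theta_n-\theta_{n+1}<\pi .
\end{equation}

Next we choose a continuous argument $\phi_n$ of $v_n$. In the Dirichlet case we take $\phi_n=\theta_n$. In the Neumann case $[w_n,v_n]>0$. The scalar product of $w_n$ and $v_n$ is $\frac12(|w_n|^2)'-\sigma|w_n|^2/t$. This is negative, because $(|w_n|^2)'<0$ by Nicholson's formula, see Sections 13.73 and 13.74 of \cite{Watson}. So we can arrange that
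\begin{equation}
\label{eq:phi}
\pi/2<\phi_n-\theta_n<\pi .
\end{equation}

If $n\in\cN$, then $\phi_n(y)-\phi_n(x)=\pi N_n$ for an integer $N_n$, by (\ref{eq:parallel}). The radial eigenfunction of degree $n$ is $t^{-\sigma}[v_n(x),w_n(t)]$, and it vanishes where $\theta_n(t)-\phi_n(x)\in\pi\IZ$. So it has $N_n-1$ zeros in $(x,y)$ in the Dirichlet case. By (\ref{eq:phi}) it has $N_n$ zeros there in the Neumann case.

By Sturm's Theorem the eigenfunction belonging to $\lambda_{n,j}$ has exactly $j$ interior zeros. By the min-max principle $\lambda_{n,j}$ is strictly increasing in $n$. So $N_l>N_m$, and the function $\psi=\phi_l-\phi_m$ satisfies
\begin{equation}
\label{eq:psi}
\psi(y)-\psi(x)\ge\pi .
\end{equation}
It remains to check that if $(l,m)$ is not spaced, then $\psi$ stays in an open interval of length $\pi$, contradicting (\ref{eq:psi}).

If $m=l+1$ in the Dirichlet case, this is (\ref{eq:theta}).

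If $m=l+1$ in the Neumann case, then $v_l$ is a non-negative combination of $w_l$ and $-w_{l+1}$. Thus $\phi_l\le\theta_{l+1}+\pi$. Now (\ref{eq:theta}) and (\ref{eq:phi}) put both $\phi_l$ and $\phi_{l+1}$ in $(\theta_{l+1}+\pi/2,\theta_{l+1}+\pi]$. So $|\psi|<\pi/2$.

If $(l,m)=(0,2)$ in the Neumann case, then $v_0=-w_1$ and $v_2=w_1-(2+2\sigma)w_2/t$ are never parallel. So $\psi$ avoids $\pi\IZ$.
\end{proof}

\subsection{Expanding the cross-ratios}

Let $K(b_1,\ldots,b_j)$ be the determinant of the tridiagonal matrix with diagonal $b_1,\ldots,b_j$ and with $1$ on the two adjacent diagonals. The empty determinant is $1$, and
\begin{equation}
\label{eq:K}
K(b_1,\ldots,b_j)=b_jK(b_1,\ldots,b_{j-1})-K(b_1,\ldots,b_{j-2})\qquad(j\ge2).
\end{equation}
For a spaced pair $(l,m)$ we define $L_{l,m}\in\IQ[z]$ by
\begin{equation*}
L_{l,m}(z)=
\begin{cases}
-K(c_{l+1}z,\ldots,c_{m-1}z) & \text{(Dirichlet)},\\
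K\bigl(lz,c_{l+1}z,\ldots,c_{m-1}z,(m+2\sigma)z\bigr) & \text{(Neumann)}.
\end{cases}
\end{equation*}
Up to sign, the first is a Lommel polynomial.

\begin{lemma}
\label{lem:lommel}
Let $(l,m)$ be spaced.
\begin{enumerate}
\item[(i)] We have $[v_l(t),v_m(t)]=\frac{2}{\pi t}L_{l,m}(1/t)$.
\item[(ii)] The polynomial $L_{l,m}$ is non-zero, and it is even or odd. Its zeros are real and simple, and $L_{l,m}(0)=0$ if and only if $m-l$ is even.
\item[(iii)] As $t\to 0$ we have
\begin{equation*}
L_{l,m}(1/t)=C_{l,m}\,t^{l-m+e_l}\bigl(1+(\alpha_l+\beta_m)t^2+O(t^4)\bigr)
\end{equation*}
with $C_{l,m}\neq 0$. In the Dirichlet case
\begin{equation*}
e_l=1,\qquad \alpha_l=-\frac{1}{4(l+\sigma+1)},\qquad \beta_m=\frac{1}{4(m+\sigma-1)}.
\end{equation*}
In the Neumann case
\begin{equation*}
e_l=-1,\qquad \alpha_l=-\frac{1+2/l}{4(l+\sigma+1)},\qquad
\beta_m=\frac{1-2/(m+2\sigma)}{4(m+\sigma-1)},
\end{equation*}
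except that $e_0=1$ and $\alpha_0=-1/(4\sigma+8)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The numbers $k_n=-\frac{\pi t}{2}[v_l,w_n]$ satisfy $k_{n+1}=(c_n/t)k_n-k_{n-1}$. In the Dirichlet case $k_l=0$ and $k_{l+1}=1$, so (i) follows from (\ref{eq:K}). In the Neumann case $k_l=1$ and $k_{l+1}=l/t$, so $k_n=K(l/t,c_{l+1}/t,\ldots,c_{n-1}/t)$ for $n>l$. The last expression in (\ref{eq:vneumann}) gives
\begin{equation*}
\frac{\pi t}{2}[v_l,v_m]=\frac{m+2\sigma}{t}k_m-k_{m-1},
\end{equation*}
and (i) follows again.

Suppose $b_1,\ldots,b_j$ are positive. Then $K(b_1z,\ldots,b_jz)$ is $b_1\cdots b_j$ times the characteristic polynomial of a real symmetric tridiagonal matrix whose entries next to the diagonal are non-zero. So its zeros are real and simple. By (\ref{eq:K}) it has the parity of $j$, it equals $\pm1$ at $z=0$ if $j$ is even, and for $j\ge1$ we have
\begin{equation}
\label{eq:Kexp}
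K(b_1z,\ldots,b_jz)=b_1\cdots b_j\,z^j\left(1-z^{-2}\sum_{i=1}^{j-1}\frac{1}{b_ib_{i+1}}+O(z^{-4})\right).
\end{equation}
This applies directly to $L_{l,m}$, unless $l=0$ in the Neumann case. There $m\ge 3$, and we apply it to
\begin{equation*}
L_{0,m}(z)=-K\bigl(c_2z,\ldots,c_{m-1}z,(m+2\sigma)z\bigr).
\end{equation*}
Part (ii) follows. For (iii) we use (\ref{eq:Kexp}) and the telescoping sum
\begin{equation*}
\sum_{i=l+1}^{m-2}\frac{1}{c_ic_{i+1}}=\frac{1}{4(l+\sigma+1)}-\frac{1}{4(m+\sigma-1)}.
\end{equation*}
In the Neumann case with $l\ge1$ we must add the two end terms $1/(lc_{l+1})$ and $1/(c_{m-1}(m+2\sigma))$. With $l=0$ the sum starts at $i=2$ and only the second end term appears.
\end{proof}

Let $l_1<l_2<l_3<l_4$ be pairwise spaced. Their cross-ratio is the rational function
\begin{equation}
\label{eq:rho}
\rho(t)=\frac{L_{l_1,l_2}(1/t)\,L_{l_3,l_4}(1/t)}{L_{l_1,l_3}(1/t)\,L_{l_2,l_4}(1/t)}\in\IQ(t).
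\end{equation}
Since $l_2\ge 1$ we have $e_{l_2}=e_{l_3}$. So Lemma \ref{lem:lommel} yields
\begin{equation}
\label{eq:rhoexp}
\rho(t)=C\,t^{2g}E(t^2),\qquad E(u)=1+\kappa u+\cdots\in\IQ[[u]],
\end{equation}
where $C\neq 0$ and
\begin{equation}
\label{eq:kappa}
g=l_3-l_2\ge 2,\qquad \kappa=F(l_2)-F(l_3),\qquad F(l)=\beta_l-\alpha_l .
\end{equation}
The outer degrees $l_1$ and $l_4$ have dropped out of $g$ and $\kappa$. Note that $l_2\ge 2$ in the Dirichlet case and $l_2\ge 3$ in the Neumann case.

\begin{lemma}
\label{lem:convex}
As a function of a real variable, $F$ is strictly convex on $[2,\infty)$ in the Dirichlet case and on $[3,\infty)$ in the Neumann case.
\end{lemma}
\begin{proof}
Put $\nu=l+\sigma$. In the Dirichlet case $4F=1/(\nu-1)+1/(\nu+1)$, and the claim is clear. In the Neumann case
\begin{equation*}
4F=\frac{1}{\nu-1}+\frac{1}{\nu+1}+\frac{2}{(\nu+1)(\nu-\sigma)}-\frac{2}{(\nu-1)(\nu+\sigma)}.
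\end{equation*}
If $P$ and $Q$ are monic and linear in $\nu$, the second derivative of $1/(PQ)$ is
\begin{equation*}
\frac{2}{P^3Q}+\frac{2}{P^2Q^2}+\frac{2}{PQ^3}.
\end{equation*}
So for fixed $\nu\ge3$ the second derivative of $4F$ with respect to $\nu$ increases with $\sigma\in[0,\nu)$. At $\sigma=0$ we have $4F=4/\nu-1/(\nu-1)-1/(\nu+1)$, with second derivative
\begin{equation*}
\frac{2}{\nu^3}\left(4-\Bigl(1-\frac1\nu\Bigr)^{-3}-\Bigl(1+\frac1\nu\Bigr)^{-3}\right).
\end{equation*}
The sum of the two subtracted terms is a power series in $1/\nu$ with non-negative coefficients. For $\nu\ge3$ it is therefore at most $27/8+27/64<4$.
\end{proof}

\subsection{Excluding a common component}

We can now prove Theorem \ref{thm:trans}. For $l<m$ in $\cN$, we get from (\ref{eq:parallel}) and Lemmas \ref{lem:spaced} and \ref{lem:lommel}(i) that
\begin{equation}
\label{eq:LL}
y^{-1}L_{l,m}(1/y)=\mu_l\mu_m\,x^{-1}L_{l,m}(1/x).
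\end{equation}
This holds for every eigenvalue $\lambda>0$. In the present case one of $x,y$ is transcendental, so one side is non-zero, and then so is the other.

Suppose $\cN$ contains $l_1<l_2<l_3<l_4$. The factors $\mu_l$ cancel in (\ref{eq:rho}), and we are left with
\begin{equation}
\label{eq:rhoxy}
\rho(x)=\rho(y).
\end{equation}
By (\ref{eq:rhoexp}) the function $\rho$ is not constant. So $x$ and $y$ are both transcendental, and they are algebraically dependent.

If $b/a$ is algebraic, then (\ref{eq:rhoxy}) implies $\rho(t)=\rho(bt/a)$ identically. Now (\ref{eq:rhoexp}) gives $(b/a)^{2g}=1$, which is absurd. This proves the second assertion of the theorem.

For the first assertion, suppose $\cN$ contains $l_1<\cdots<l_5$. Let $\rho_1$ be the cross-ratio of $l_1,\ldots,l_4$ and let $\rho_2$ be that of $l_2,\ldots,l_5$. Then
\begin{equation}
\label{eq:two}
\rho_1(x)=\rho_1(y),\qquad \rho_2(x)=\rho_2(y).
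\end{equation}
We use the same subscripts for the quantities in (\ref{eq:rhoexp}). By (\ref{eq:kappa}) and Lemma \ref{lem:convex},
\begin{equation}
\label{eq:slopes}
\frac{\kappa_1}{g_1}=\frac{F(l_2)-F(l_3)}{l_3-l_2}>\frac{F(l_3)-F(l_4)}{l_4-l_3}=\frac{\kappa_2}{g_2}.
\end{equation}

The field $\IQbar(x,y)$ is a function field in one variable over $\IQbar$. Completing it at a zero of $x$, we embed it in a field of Laurent series $\IQbar((\tau))$ with $\ord x>0$. There are two possibilities for $y$.

First suppose $\ord y>0$. We may substitute both $x$ and $y$ in (\ref{eq:rhoexp}). So (\ref{eq:two}) gives $H(x^2)=H(y^2)$ for the power series
\begin{equation*}
H(u)=E_1(u)^{g_2}E_2(u)^{-g_1}=1+(g_2\kappa_1-g_1\kappa_2)u+\cdots .
\end{equation*}
By (\ref{eq:slopes}) the series $H-1$ is invertible under composition. Hence $x^2=y^2$, contrary to $0<a<b$.

Next suppose $\ord y\le 0$, and let $\eta\in\IQbar$ be the constant term of $1/y$. Write $R_i(z)=\rho_i(1/z)$. By (\ref{eq:two}) and (\ref{eq:rhoexp}),
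\begin{equation}
\label{eq:orders}
\ord R_i(1/y)=2g_i\ord x>0\qquad(i=1,2).
\end{equation}
So $R_1$ and $R_2$ both vanish at $\eta$. We claim that both zeros are simple.

For $1\le i<j\le 5$ let $\epsilon_{ij}$ be the order of $L_{l_i,l_j}$ at $\eta$. It is $0$ or $1$ by Lemma \ref{lem:lommel}(ii). If $\eta\neq0$, then $\epsilon_{ij}=1$ means that the non-zero vectors $v_{l_i}(1/\eta)$ and $v_{l_j}(1/\eta)$ are parallel. If $\eta=0$, it means that $l_i$ and $l_j$ have the same parity. In both cases the condition is an equivalence relation between $i$ and $j$. The orders of $R_1$ and $R_2$ at $\eta$ are
\begin{equation*}
\epsilon_{12}+\epsilon_{34}-\epsilon_{13}-\epsilon_{24}
\qquad\text{and}\qquad
\epsilon_{23}+\epsilon_{45}-\epsilon_{24}-\epsilon_{35}.
\end{equation*}
If $\epsilon_{23}=1$, then $\epsilon_{12}=\epsilon_{13}$ and $\epsilon_{24}=\epsilon_{34}$, so the first order is zero. Likewise the second is zero if $\epsilon_{34}=1$. Hence $\epsilon_{23}=\epsilon_{34}=0$, and both orders are at most $1$, as claimed.

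Now (\ref{eq:orders}) shows that
\begin{equation*}
\ord(1/y-\eta)=2g_1\ord x=2g_2\ord x .
\end{equation*}
Thus $g_1=g_2$, and $1/y-\eta=O(x^4)$ because $g_1\ge2$. The quotient $R_2/R_1$ is regular at $\eta$. So $\rho_2(y)/\rho_1(y)$ is a constant plus $O(x^4)$. By (\ref{eq:two}) it also equals
\begin{equation*}
\frac{\rho_2(x)}{\rho_1(x)}=\frac{C_2}{C_1}\bigl(1+(\kappa_2-\kappa_1)x^2+O(x^4)\bigr).
\end{equation*}
We conclude that $\kappa_1=\kappa_2$. Together with $g_1=g_2$ this contradicts (\ref{eq:slopes}), and Theorem \ref{thm:trans} is proved.\qed

\section{$x$ and $y$ are algebraic and $d$ is odd}
\label{sec:odd}

Here the Bessel functions are elementary, and we can rule the case out.

\begin{theorem}
\label{thm:odd}
If $d$ is odd, there is no eigenvalue $\lambda>0$ for which $x$ and $y$ are both algebraic.
\end{theorem}
\begin{proof}
We identify $\IR^2$ with $\IC$, so that $w_l=J_{l+\sigma}+iY_{l+\sigma}$ on $t>0$. For the orders $-1/2$ and $1/2$ this function is $\sqrt{2/(\pi t)}\,e^{it}$ times $1$ and $-i$, respectively. By (\ref{eq:rec}) and (\ref{eq:vneumann}),
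\begin{equation*}
v_l(t)=\sqrt{2/(\pi t)}\,e^{it}q_l(1/t)
\end{equation*}
for a polynomial $q_l$ over $\IQ(i)$. It has no positive zero, since $v_l(t)\neq0$.

Suppose $x$ and $y$ are algebraic and take $l\in\cN$. By (\ref{eq:parallel}) the number $e^{i(y-x)}q_l(1/y)/q_l(1/x)$ is real and non-zero. Dividing it by its complex conjugate, we see that $e^{2i(y-x)}$ is algebraic. But $2i(y-x)$ is algebraic and non-zero, so this contradicts the Hermite--Lindemann Theorem.
\end{proof}

\section{$x$ and $y$ are algebraic and $d$ is even}
\label{sec:even}

Now the orders $l+\sigma$ are integers, and we obtain slightly less.

\begin{theorem}
\label{thm:even}
If $d$ is even, there is at most one eigenvalue $\lambda>0$ for which $x$ and $y$ are both algebraic. If this eigenvalue exists and has $\#\cN\ge 2$, then $x$ and $y$ are totally real.
\end{theorem}

With Euler's constant $\gamma$ we have
\begin{equation}
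\label{eq:G}
\frac{\pi}{2}Y_0(t)=\Bigl(\log\frac t2+\gamma\Bigr)J_0(t)+G(t),
\end{equation}
where
\begin{equation*}
G(t)=\sum_{n\ge 1}(-1)^{n+1}\Bigl(1+\frac12+\cdots+\frac1n\Bigr)\frac{(t/2)^{2n}}{n!^2}.
\end{equation*}
Both $J_0$ and $G$ are $E$-functions.

We use the Siegel--Shidlovsky Theorem \cite{Shidlovskii} in the following form. Let $f=(f_1,\ldots,f_n)$ be a vector of $E$-functions with $f'=Af$ for a matrix $A$ over $\IQbar(t)$ that has no pole at $t=1$. Then the transcendence degree of $f_1(1),\ldots,f_n(1)$ over $\IQbar$ equals that of $f_1,\ldots,f_n$ over $\IQbar(t)$. The idea of applying it to $G$ is Mahler's \cite{Mahler}, and the next lemma is a routine version for several points.

\begin{lemma}
\label{lem:indep}
Let $\xi_1,\ldots,\xi_s$ be distinct positive algebraic numbers. Then the $3s$ numbers $J_0(\xi_j),J_1(\xi_j),G(\xi_j)$ are algebraically independent.
\end{lemma}
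\begin{proof}
As the $\xi_j^2$ are distinct and non-zero, the $3s$ functions
\begin{equation*}
J_0(\xi_jt),\qquad J_0'(\xi_jt),\qquad Y_0(\xi_jt)
\end{equation*}
are algebraically independent over $\IC(t)$. This goes back to Siegel \cite{Siegel}; see Kolchin \cite{Kolchin}. (Each of the $s$ Bessel equations has differential Galois group ${\rm SL}_2$. By Goursat's Lemma the group of their sum is ${\rm SL}_2^s$ unless two of the adjoint systems are isomorphic. But these are distinguished by their exponential factors $e^{\pm2i\xi_jt}$ at infinity.)

The field generated by these functions over $\IC(t)$ is thus a Picard--Vessiot field with group ${\rm SL}_2^s$. If $\log t$ were algebraic over it, a normalized trace would give an element of the field with derivative $1/t$. The group would then have the additive group as a quotient, which it does not. So $\log t$ is transcendental over this field. By (\ref{eq:G}), the $3s$ functions $J_0(\xi_jt),J_0'(\xi_jt),G(\xi_jt)$ are algebraically independent over $\IC(t)$.

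From (\ref{eq:G}), Bessel's equation and the Wronskian formula we get
\begin{equation}
\label{eq:Gode}
G''+\frac{G'}{t}+G=-\frac{2J_0'}{t},\qquad
J_0G'-J_0'G+\frac{J_0^2}{t}=\frac1t .
\end{equation}
So the $4s$ $E$-functions $J_0(\xi_jt),J_0'(\xi_jt),G(\xi_jt),G'(\xi_jt)$ satisfy a linear system over $\IQbar(t)$ whose only finite pole is $t=0$. Their values at $t=1$ therefore have transcendence degree at least $3s$. We have $J_0(\xi_j)\neq 0$ by \cite{Siegel}, so the second equation in (\ref{eq:Gode}) expresses $G'(\xi_j)$ in terms of the other three values at $\xi_j$. The lemma follows, as $J_0'=-J_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:even}]
Let $p_l(t)$ and $q_l(t)$ be the coordinates of $v_l(t)$. By (\ref{eq:rec}) and (\ref{eq:vneumann}) there are $A_l,B_l\in\IQ[1/t]$ with
\begin{equation*}
p_l=A_lJ_0+B_lJ_1,\qquad q_l=A_lY_0+B_lY_1 .
\end{equation*}
Let $\xi>0$ be algebraic. Then $A_l(\xi)$ and $B_l(\xi)$ are not both zero, so $p_l(\xi)\neq0$ by Lemma \ref{lem:indep}. Using $J_1Y_0-J_0Y_1=2/(\pi t)$ and (\ref{eq:G}), we find
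\begin{equation*}
\frac{\pi}{2}\,\frac{q_l(\xi)}{p_l(\xi)}
=\log\frac{\xi}{2}+\gamma+\frac{G(\xi)}{J_0(\xi)}-\frac{B_l(\xi)}{\xi J_0(\xi)p_l(\xi)} .
\end{equation*}

Suppose $\lambda>0$ is an eigenvalue with $x$ and $y$ algebraic, and take $l\in\cN$. By (\ref{eq:parallel}) the left side is the same for $\xi=x$ and $\xi=y$. Hence
\begin{equation}
\label{eq:log}
\log\frac ba+\frac{G(y)}{J_0(y)}-\frac{G(x)}{J_0(x)}\in\IQbar\bigl(J_0(x),J_1(x),J_0(y),J_1(y)\bigr).
\end{equation}

Suppose $\lambda'>\lambda$ is a second such eigenvalue, giving $x'$ and $y'$. Subtracting the two relations (\ref{eq:log}) removes the logarithm. We see that $G(y')$ lies in the field generated over $\IQbar$ by $G(x),G(y),G(x')$ and the values of $J_0$ and $J_1$ at $x,y,x',y'$. But $y'$ is larger than each of $x,y,x'$, so this contradicts Lemma \ref{lem:indep}. The first assertion follows.

For the second, let $l<m$ lie in $\cN$. If the two sides of (\ref{eq:LL}) were non-zero, then
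\begin{equation*}
\mu_l\mu_m=\frac{p_l(y)p_m(y)}{p_l(x)p_m(x)}
\end{equation*}
would be algebraic. The numerator is a non-zero quadratic form over $\IQbar$ in $J_0(y),J_1(y)$, and the denominator is one in $J_0(x),J_1(x)$. This again contradicts Lemma \ref{lem:indep}. So $1/x$ and $1/y$ are zeros of $L_{l,m}$. This polynomial has rational coefficients and only real zeros, and therefore $x$ and $y$ are totally real.
\end{proof}

\section{The multiplicities are bounded}
\label{sec:main}

It remains to put the three cases together.

\begin{theorem}
\label{thm:main}
Let $\Omega$ be a spherical shell in $\IR^d$ with radii $0<a<b$, with the Dirichlet or the Neumann condition.
\begin{enumerate}
\item[(i)] Every eigenvalue $\lambda>0$, with at most one exception, satisfies $\#\cN\le 4$, and even $\#\cN\le 3$ if $b/a$ is algebraic.
\item[(ii)] There is no exception unless $d$ is even and $b/a$ is a totally real algebraic number.
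\item[(iii)] If $d=2$, the multiplicities are bounded. Apart from the possible exception they are at most $8$, and at most $6$ if $b/a$ is algebraic.
\item[(iv)] For any $d$, the multiplicity of $\lambda$ is $O(\lambda^{d/2-1})$ as $\lambda\to\infty$, and the exponent is best possible.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem \ref{thm:trans}, an eigenvalue that violates a bound in (i) has $x$ and $y$ algebraic. By Theorem \ref{thm:odd} the dimension is then even. By Theorem \ref{thm:even} the eigenvalue is unique, and $b/a=y/x$ is totally real. This gives (i) and (ii).

Part (iii) follows because each degree contributes at most $2$ in the plane, the Neumann eigenvalue $0$ is simple, and a single eigenvalue has finite multiplicity.

For (iv), the min-max principle applied to (\ref{eq:radial}) gives
\begin{equation*}
\frac{l(l+d-2)}{b^2}\le\lambda_{l,0}\le\frac{l(l+d-2)}{a^2}+\lambda_{0,0}.
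\end{equation*}
The space of spherical harmonics of degree $l$ has dimension of order $(l+1)^{d-2}$. By the first inequality each $l\in\cN$ is at most $b\sqrt\lambda$, so (i) yields the upper bound. The second inequality shows that its order is attained at $\lambda=\lambda_{l,0}$ as $l\to\infty$.
\end{proof}

To remove the exception it would be enough to know that $\log(b/a)$ never satisfies a relation (\ref{eq:log}) with algebraic $x$ and $y$. We are unable to prove this, and our argument gives no absolute bound for the multiplicity of that one eigenvalue.

\end{document}
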